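\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\R}{\mathbb R}
\newcommand{\br}{\bar\varrho}
\newcommand{\st}{{\rm st}}

\title{Plane-symmetric galaxies, oscillating modes, and the sharp rate of gravitational Landau damping\thanks{2020 MSC: 35P25, 35Q83, 35Q85, 47A10, 85A05.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the plane-symmetric gravitational Vlasov-Poisson system, linearized at a polytrope with exponent $k\geq1$ or at a King steady state. There is no external potential and no small parameter. For all these steady states we prove that the Antonov operator has no singular continuous spectrum and only finitely many eigenvalues, counted with multiplicity and including the embedded ones. Hence every solution is the sum of a stationary solution, finitely many oscillating modes, and a Landau damped part. For polytropes with $k\geq5/2$ we prove that there are no eigenvalues at all. In this case the gravitational force converges for all data of finite energy, and it converges at the rate $t^{-3/2}$ for smooth data. No nonstationary solution has a faster rate. Finally, we show that for some King steady state an eigenvalue does belong to the absolutely continuous spectrum, at the edge of a band.
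\end{abstract}

\section{Introduction}

A basic question of stellar dynamics is whether a stable galaxy relaxes after a small disturbance, or keeps oscillating \cite{bt}. We study it for plane-symmetric systems, which model the vertical structure of a disk. The distribution function $\mathfrak f(t,x,v)=\mathfrak f(t,-x,-v)$, $x,v\in\R$, solves the gravitational Vlasov-Poisson system
\[
\partial_t\mathfrak f+v\,\partial_x\mathfrak f-\partial_x\mathfrak U\,\partial_v\mathfrak f=0,\qquad
\mathfrak U(t,x)=2\pi\iint|x-x'|\,\mathfrak f(t,x',v)\,dv\,dx'.
\]
We take steady states $\varphi(E)$, where $E=v^2/2+U(x)$ and the steady potential is normalized by $U(0)=0$. With a cutoff energy $E_0>0$, the polytropes and the King steady states are, respectively,
\begin{equation}\label{models}
\varphi(E)=(E_0-E)_+^k,\quad k\geq1,\qquad\qquad \varphi(E)=\big(e^{E_0-E}-1\big)_+ .
\end{equation}
Put $\mathfrak f=\varphi(E)+\varepsilon|\varphi'(E)|f$, $w:=4\pi|\varphi'(E)|$ and $\cD:=v\partial_x-U'(x)\partial_v$. To first order in $\varepsilon$,
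\begin{equation}\label{lin}
\partial_tf+\cD f+vF=0,\qquad F=F[f]:=\int_0^x\!\!\int wf\,dv\,dx',
\end{equation}
on the set $\Sigma:=\{E<E_0\}$. The perturbation of the gravitational force is $-F$. Landau damping means that $F(t)$ converges to a stationary field.

Equation \eqref{lin} reduces to a wave equation for the selfadjoint Antonov operator $\cA$. Weder \cite{we} developed the scattering theory of $\cA$ for the steady states \eqref{models}. He proved that $\sigma_{\rm sing}(\cA)\cap\sigma_{\rm ac}(\cA)$ lies in a closed set of measure zero, and that the force tends to zero, without a rate, for data in the absolutely continuous subspace \cite[Theorems 3.7 and 6.2]{we}. This leaves open how large that subspace is. Our results are as follows.
\begin{enumerate}
\item[(A)] For every steady state \eqref{models} the absolutely continuous subspace has \emph{finite codimension}. The singular continuous spectrum is empty, and the eigenvalues have finite total multiplicity (Theorems \ref{finite} and \ref{nosc}).
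\item[(B)] For polytropes with $k\geq5/2$ the spectrum is \emph{purely absolutely continuous}, and Landau damping holds for all data of finite energy (Theorems \ref{noeig} and \ref{damping}).
\item[(C)] For $k\geq5/2$ and $C^2$ data the force converges in $L^2$ at the rate $t^{-3/2}$. If it converges as $o(t^{-3/2})$, then the solution is stationary (Theorem \ref{rate}).
\item[(D)] The set $\sigma_{\rm sing}(\cA)\cap\sigma_{\rm ac}(\cA)$, which is finite by (A), is not empty for some King steady state. Moreover, (B) fails for $k$ slightly larger than $1$ (Theorem \ref{examples}).
\end{enumerate}
To the best of our knowledge, (B) and (C) are the first results on linear Landau damping for all data, within a symmetry class, around a steady state of the Vlasov-Poisson system that is held together by its own gravity alone. The proof of (B) rests on an exact virial identity in which most of the self-gravitation has a favourable sign. The delicate point in (A) is the high frequency regime for $k=1$ and for the King states, where the resolvent is singular at infinitely many thresholds. We settle it by showing that a certain function built from the steady state is positive definite.

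The paper is organized as follows. Subsection \ref{prev} reviews earlier work. Section \ref{prel} introduces the steady states, the angle variables and the Antonov operator. In Section \ref{spec} we prove (A), in Section \ref{vir} the spectral part of (B), and in Section \ref{osc} we prove (D). Section \ref{lan} treats the large time dynamics. Section \ref{concl} states what remains open. The Appendix contains two results on oscillatory integrals.

\subsection{Previous results}\label{prev}
The operator $\cA$ and its positivity go back to Antonov \cite{ant}. Mathur \cite{ma} reduced the search for oscillating modes to a compact operator acting on functions of $x$. This Birman-Schwinger principle was made rigorous by Had\v zi\'c, Rein and Straub \cite{hrs} and by Kunze \cite{ku}. In \cite{hrs} the essential spectrum is identified, and an eigenvalue below it is found for the planar King states and for planar polytropes with small exponent, including $k=1$. In spherical symmetry, Moreno, Rioseco and Van Den Bosch \cite{mrv} identified the absolutely continuous spectrum and, under an integrability condition, bounded the number of eigenvalues in the first gap. They left open the absence of singular continuous spectrum, and the finiteness of that number when the condition fails. Result (A) answers the planar versions of both questions.

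For \emph{small} spherical steady states around a \emph{point mass}, Had\v zi\'c, Rein, Schrecker and Straub \cite{hrss} proved absence of eigenvalues for $k>1$, and Had\v zi\'c and Schrecker \cite{hs} proved decay rates for more regular states. Had\v zi\'c and Moreno \cite{hm} excluded embedded eigenvalues for a class of BGK waves, again with a small parameter. For the scattering theory of BGK waves see \cite{we2}. Damping around large inhomogeneous states is known in the HMF model, where the interaction has finite rank \cite{fhr,bghp}. Rates for the pure transport equation are proved in \cite{cl,hrss2}, by integrations by parts of the kind that we use in the Appendix.

We borrow several other ideas. The passage from H\"older exponents above $1/2$ to the absence of singular continuous spectrum is classical \cite[Chapter 4]{ya}. The vanishing of resonant Fourier coefficients is also the starting point of \cite{hrss,hm}. Virial identities are a standard tool for Schr\"odinger operators \cite[Section XIII.13]{rs}, and the weight $M$ in ours is the one in the formula of Chow and Wang \cite{cw} for the derivative of the period. Our Hardy inequality is a variant of the usual proof of Antonov's bound, for which see \cite{hrs,ku}. The use of a Volterra equation to obtain rates is customary in Landau damping, see for example \cite{fhr}.

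\section{Preliminaries}\label{prel}
\subsection{Notations and steady states}
The letters $C,c$ denote positive constants that may depend on the steady state and change from line to line. Double integrals are over $\Sigma$ with respect to $dx\,dv$, and $w$ is extended by zero for $E>E_0$. By $w(E_0)$ we mean the limit from the left. It is positive for $k=1$ and for the King states, and zero for $k>1$. In every case $w$ is H\"older continuous on $[0,E_0]$. Define
\begin{equation}\label{rho}
\varrho(s):=4\pi\int\varphi(s+v^2/2)\,dv=\int w(s+v^2/2)\,v^2\,dv,\qquad 0\leq s\leq E_0 .
\end{equation}
For a polytrope $\varrho(s)=c(E_0-s)^{k+1/2}$. For a King state, expanding the exponential gives $\varrho(s)=\sum_{j\geq1}c_j(E_0-s)^{j+1/2}$ with $c_j>0$. The steady potential is the even solution of $U''=\varrho(U)$, $U(0)=0$, and $R>0$ is defined by $U(R)=E_0$. The mass increases with $E_0$ from $0$ to $\infty$, so these are exactly the steady states of \cite{we}. We set
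\[
\br(s):=\frac1s\int_0^s\varrho(s')\,ds',\qquad M(s):=1-\frac{\varrho(s)}{\br(s)},\qquad \xi(x):=\frac{2U(x)}{U'(x)} .
\]
The function $\br$ is smooth on $[0,E_0)$ and $C^2$ on $[0,E_0]$, where $\br>0$ and $\br'<0$. It is $C^3$ on $[0,E_0]$ if $k\geq5/2$. When $\varrho,\br,M$ appear as functions of $x$, their argument is $U(x)$. We have $cx^2\leq U(x)\leq Cx^2$ on $[-R,R]$, and
\begin{equation}\label{ids}
U'^2=2U\br,\qquad s\,\br'(s)=-M\br,\qquad \xi^2=2U/\br,\qquad \xi'=1+M,\qquad 0\leq M\leq1 .
\end{equation}

\subsection{Energy-angle variables}
Define the polar angle $\alpha$ by ${\rm sign}(x)\sqrt{2U}=\sqrt{2E}\sin\alpha$ and $v=\sqrt{2E}\cos\alpha$. By \eqref{ids},
\[
\cD=a\,\partial_\alpha,\qquad a:=\br(E\sin^2\alpha)^{1/2}.
\]
Time along an orbit satisfies $dt=d\alpha/a$, and $dx\,dv=dE\,dt$. We write $\oint$ for the integral with respect to $dt$ over one period. Put
\[
T(E):=\int_0^{2\pi}\frac{d\alpha}{a},\qquad \Omega(E):=\frac{4\pi}{T(E)},\qquad \theta=\Theta(E,\alpha):=\Omega(E)\int_0^\alpha\frac{d\alpha'}{a}.
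\]
Then $\cD=\Omega\,\partial_\theta$. The functions $\Omega,\Theta$ are $C^2$ for $0\leq E\leq E_0$, and $C^3$ if $k\geq5/2$. Moreover $\Omega'<0$ on the \emph{closed} interval $[0,E_0]$. Plane-symmetric functions are $2\pi$-periodic in $\theta$, and the reflection $x\mapsto-x$ is $\theta\mapsto-\theta$.

For $x\geq0$ and $E>U(x)$ let $\theta(x,E):=\Theta(E,\arcsin\sqrt{U(x)/E})$. We extend it continuously by $\pi$ for $E\leq U(x)$. Since $\partial_E\arcsin\sqrt{U/E}=-\sqrt U/(2E\sqrt{E-U})$, the chain rule gives
\begin{equation}\label{dtheta}
|\partial_E\theta(x,E)|+(E-U)\,|\partial_E^2\theta(x,E)|\leq \frac{C}{\sqrt{E(E-U)}},\qquad U=U(x)<E\leq E_0 .
\end{equation}
Let $\cG$ be the space of odd functions in $L^2(-R,R)$, and let $X\subset\cG$ be the subspace on which $\|F\|_X:=\operatorname{ess\,sup}|x|^{-1/4}|F(x)|$ is finite. For $l\geq1$ let $s_l(E)\in\cG$ be the odd function that equals $\sin(l\theta(x,E))$ for $x>0$. It vanishes where $U(x)\geq E$.

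\begin{proposition}\label{sl}
The following estimates hold for $E,E'\in(0,E_0]$.
\begin{enumerate}
\item[\rm(a)] $|s_l(E)(x)|\leq\min(1,Cl|x|E^{-1/2})$ and $\|s_l(E)\|\leq CE^{1/4}$.
\item[\rm(b)] $\|s_l(E)-s_l(E')\|\leq Cl^{1/2}|E-E'|^{1/4}$. If $E,E'\geq\delta>0$, this norm is at most $C_{l,\delta}|E-E'|^{3/4}$.
\item[\rm(c)] For $F\in X$ the function $(F,s_l(E))$ is absolutely continuous on $[0,E_0]$, vanishes at $E=0$, and its derivative is bounded by $Cl\|F\|_XE^{-3/8}$.
\end{enumerate}
\end{proposition}
\begin{proof}
On the support of $s_l(E)$ we have $|x|\leq C\sqrt E$ and $\theta\leq C\sqrt{U/E}$. This gives (a). By \eqref{dtheta} and the boundedness of $T$, $\|\partial_Es_l(E)\|_{L^1}\leq ClE^{-1/2}$, and (c) follows. It also follows that $\|s_l(E)-s_l(E')\|_{L^1}\leq Cl|\sqrt E-\sqrt{E'}|$. The $L^\infty$ norm of this difference is at most $2$, and by \eqref{dtheta} it is at most $C_{l,\delta}|E-E'|^{1/2}$ if $E,E'\geq\delta$. Interpolation gives (b).
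\end{proof}

\subsection{Linearization. The Antonov operator}
Let $L^2_w$ be the space of plane-symmetric functions in $L^2(\Sigma,w\,dx\,dv)$. These are the data of finite energy. Let $\cH$ be the subspace of functions that are odd in $v$, and hence in $x$. Its elements have the form
\[
u=\sum_{l\geq1}u_l(E)\sin l\theta,\qquad \|u\|^2=\sum_{l\geq1}\int_0^{E_0}|u_l|^2\,\frac{2\pi w}{\Omega}\,dE .
\]
The operator $\cA_0:=-\cD^2$ multiplies $u_l$ by $l^2\Omega^2$. Its spectrum is absolutely continuous, and it is the union of the bands $[l^2\mu_0,l^2\mu_1]$, where
\[
\mu_0:=\Omega(E_0)^2,\qquad \mu_1:=\Omega(0)^2=4\varrho(0).
\]
We write $\cH^1:=D[\cA_0^{1/2}]$, with the norm $\|\cD u\|$. Define $B:\cG\to\cH$ by $BF:=vF(x)$. By \eqref{rho}, $\|B\|^2=\varrho(0)$. Using $v\,d\theta=\Omega\,dx$ at fixed $E$, and $v\,dv=dE$ at fixed $x$, we get
\begin{equation}\label{B}
(BF)_l(E)=\frac{\Omega}{\pi}(F,s_l(E)),\qquad B^*u=\int wvu\,dv=2\sum_l\int_0^{E_0}wu_l\,s_l(E)\,dE .
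\end{equation}
The Antonov operator is
\[
\cA:=\cA_0-BB^*,\qquad D[\cA]=D[\cA_0].
\]
Multiplication by $\sqrt{4\pi}\,|\varphi'|$ is a unitary equivalence between $\cA$ and the operator $\tilde\cA$ of \cite{we}.

\begin{proposition}\label{basic}
Let $u\in\cH^1$.
\begin{enumerate}
\item[\rm(a)] $B^*u\in H^1_0(-R,R)$ and $(B^*u)'=\int w\,\cD u\,dv$. The operator $B^*:\cH^1\to X$ is compact.
\item[\rm(b)] On almost every orbit,
\begin{equation}\label{hardy}
\oint|\cD u|^2\geq\oint r|u|^2,\qquad r:=\br\Big(4-M+M\,\frac{E-U}{U}\Big).
\end{equation}
\item[\rm(c)] $\cA\geq\frac34\cA_0\geq\frac34\mu_0>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
For every $\psi\in C^1[-R,R]$ we have $\int\psi'B^*u\,dx=\iint wu\,\cD\psi=-\iint w\psi\,\cD u$. As $\int w\,dv$ is bounded, $B^*$ is bounded from $\cH^1$ into $H^1_0$. The odd functions of $H^1_0$ embed compactly in $X$. This proves (a).

Let $\chi:=\sin2\alpha$. By \eqref{ids}, $\partial_\alpha(a^2)=-2M\br\cot\alpha$. Hence $-\cD^2\chi=\br\,(4+M(\cot^2\alpha-1))\chi=r\chi$. On each quarter of an orbit $\chi$ has one sign, and $u$ vanishes at the ends. If $u$ vanishes near the ends, then $\oint(|\cD u|^2-r|u|^2)=\oint\chi^2|\cD(u/\chi)|^2\geq0$. Since $r$ is bounded, (b) follows by density. Finally, $r\geq4\varrho$ and $|B^*u|^2\leq\varrho\int w|u|^2dv$. Thus $\|\cD u\|^2\geq4\|B^*u\|^2$, which is (c).
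\end{proof}

The generator of \eqref{lin} is a bounded perturbation of the skew-adjoint operator $-\cD$, so each $f(0)\in L^2_w$ determines a unique mild solution. Let a bar over a function on $\Sigma$ denote its average over the orbits. By Proposition \ref{basic}, $F[\cD u]=B^*u$, and
\[
f_\st:=\overline{f(0)}+\cD\cA^{-1}BF\big[\,\overline{f(0)}\,\big]
\]
is a stationary solution with the same orbit averages as $f(0)$. We put $F_\st:=F[f_\st]$. The part of $f(0)-f_\st$ that is even in $v$ is a cosine series in $\theta$ without constant term, so it belongs to $\cD\cH^1$. Substitution in \eqref{lin} now shows that
\begin{equation}\label{wave}
f(t)=f_\st+\cD u(t)-\partial_tu(t),\qquad F(t)=F_\st+B^*u(t),\qquad \partial_t^2u+\cA u=0,
\end{equation}
with $u(0)\in\cH^1$ and $\partial_tu(0)\in\cH$. The data in \cite[Theorem 6.2]{we} are odd in $v$, and for them $f_\st=0$.

\section{Spectral analysis of the Antonov operator}\label{spec}
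In this section the steady state is any of \eqref{models}. We put $\cT:=\{l^2\mu_0:l\geq1\}$. A pair $(l,E)$ is called a \emph{resonance} of $\lambda$ if $0<E<E_0$ and $l^2\Omega(E)^2=\lambda$. Each $\lambda$ has finitely many resonances.

\subsection{The operator $B^*(\cA_0-z)^{-1}B$}
Let $P_l(E):=(\,\cdot\,,s_l(E))s_l(E)$. By \eqref{B}, for $z\notin\sigma(\cA_0)$,
\begin{equation}\label{Q}
Q(z):=B^*(\cA_0-z)^{-1}B=\sum_{l\geq1}Q_l(z),\qquad Q_l(z):=\frac2\pi\int_0^{E_0}\frac{w\,\Omega\,P_l(E)}{l^2\Omega^2-z}\,dE .
\end{equation}
The singularities at $\cT$ are described by the function
\begin{equation}\label{g}
g(\zeta):=\frac{w(E_0)}{\pi|\Omega'(E_0)|}\int_{\mu_0}^{\mu_1}\frac{\mu_1-\mu}{\mu_1-\mu_0}\,\frac{d\mu}{\mu-\zeta},\qquad |g(\zeta)|\leq C\Big(1+\log_+\frac1{|\zeta-\mu_0|}\Big).
\end{equation}
It has continuous boundary values from each half-plane, except at $\mu_0$, and it vanishes at infinity.

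\begin{proposition}\label{lap}
{\rm(a)} The operator $Q(z)$ is compact. It extends continuously in norm from each half-plane to $\R\setminus\cT$, and to all of $\R$ if $w(E_0)=0$. At these points
\begin{equation}\label{im}
\operatorname{Im}(Q(\lambda\pm i0)F,F)=\pm\sum_{(l,E)}\frac{w(E)}{l^2|\Omega'(E)|}\,|(F,s_l(E))|^2,
\end{equation}
where the sum is over the resonances of $\lambda$.

{\rm(b)} Let $L$ be an integer nearest to $\sqrt{\lambda/\mu_0}$, and let $z=\lambda+i\varepsilon$. As $\lambda\to\infty$, uniformly in $\varepsilon>0$,
\[
\|Q(z)-L^{-2}g(z/L^2)P_L(E_0)\|\to0 .
\]
\end{proposition}
\begin{proof}
In the variable $\mu=\Omega(E)^2$,
\[
Q_l(z)=\frac1{l^2}\int_{\mu_0}^{\mu_1}\frac{\Phi_l(\mu)}{\mu-z/l^2}\,d\mu,\qquad \Phi_l:=\frac{w}{\pi|\Omega'|}P_l .
\]
By Proposition \ref{sl}, $\Phi_l(\mu_1)=0$, and $\Phi_l$ has H\"older norm at most $Cl^{1/2}$ for some exponent independent of $l$. After subtracting $\Phi_l(\mu_0)(\mu_1-\mu)/(\mu_1-\mu_0)$, the density vanishes at both endpoints. Privalov's theorem on Cauchy integrals of H\"older functions \cite[Chapter 1, Section 2]{ya} gives
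\[
Q_l(z)=Q_l^{\rm r}(z)+l^{-2}g(z/l^2)P_l(E_0),\qquad \|Q^{\rm r}_l(z)\|\leq Cl^{-3/2},
\]
where $Q_l^{\rm r}$ is compact, continuous on each closed half-plane, and vanishes at infinity. This and the Plemelj formula prove (a). If $l\neq L$, then $|z/l^2-\mu_0|\geq\mu_0/(2l)$, so $l^{-2}|g(z/l^2)|\leq Cl^{-2}\log(2l)$. Thus (b) follows by dominated convergence in the sum over $l$.
\end{proof}

\begin{proposition}\label{bs}
{\rm(a)} Let $\cA u=\lambda u$, $u\neq0$, and $F:=B^*u$. Then $F\neq0$, $F=\lim_{\varepsilon\downarrow0}Q(\lambda+i\varepsilon)F$,
\begin{equation}\label{ul}
u_l(E)=\frac{\Omega}{\pi}\,\frac{(F,s_l(E))}{l^2\Omega^2-\lambda},
\end{equation}
and $(F,s_l(E))=0$ at every resonance of $\lambda$.

{\rm(b)} Suppose that $\lambda\in\R\setminus\cT$, or that $\lambda\in\R$ and the steady state is a polytrope with $k>2$. If $1$ is an eigenvalue of $Q(\lambda+i0)$ or of $Q(\lambda-i0)$, then $\lambda$ is an eigenvalue of $\cA$.
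\end{proposition}
\begin{proof}
In (a) we have $(\cA_0-\lambda)u=BF$, which is \eqref{ul}. As $\cA_0$ has no eigenvalues, $F\neq0$ and $(\cA_0-\lambda-i\varepsilon)^{-1}BF\to u$. The numerator in \eqref{ul} is continuous and $u_l$ is locally square integrable, so the numerator vanishes at a resonance.

For (b), let $0\neq F=Q(\lambda\pm i0)F$ and define $u_l$ by \eqref{ul}. The modes whose band does not contain $\lambda$ add up to an element of $D[\cA_0]$. For each of the finitely many other modes the denominator has one simple zero $E_*\in[0,E_0]$.

If $0<E_*<E_0$, then $(F,s_l(E_*))=0$ by \eqref{im}, and Proposition \ref{sl}(b) gives $|u_l|\leq C|E-E_*|^{-1/4}$. If $E_*=E_0$, then $|u_l|\leq C(E_0-E)^{-1}$ and $k>2$. In both cases $\int w|u_l|^2dE<\infty$. If $E_*=0$, which happens for at most one $l$, Proposition \ref{sl}(a) gives $|u_l|\leq CE^{-3/4}$.

In all cases $wu_l$ is integrable, so dominated convergence gives $F=2\sum_l\int wu_ls_l\,dE$. A mode with $E_*=0$ contributes to $|F(x)|$ at most
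\[
C\int_0^{E_0}E^{-3/4}\min(1,|x|E^{-1/2})\,dE\leq C|x|^{1/2}.
\]
The other modes add up to an element of $\cH^1$. Hence $F\in X$, and Proposition \ref{sl}(c) improves the bound for $E_*=0$ to $|u_l|\leq CE^{-3/8}$. Therefore $u\in D[\cA_0]$, $B^*u=F\neq0$, and $\cA u=\lambda u$.
\end{proof}

\subsection{The eigenvalues of the Antonov operator}
\begin{theorem}\label{finite}
For every polytrope with $k\geq1$ and every King steady state, the eigenvectors of $\cA$ span a finite dimensional space.
\end{theorem}
\begin{proof}
\emph{Step 1. The set of eigenvalues is bounded.} If $w(E_0)=0$, then $g=0$, and the claim follows from Propositions \ref{lap}(b) and \ref{bs}(a). Let $w(E_0)>0$, and suppose that there is a sequence of eigenvalues $\lambda=\omega^2\to\infty$. Normalize the corresponding fields by $\|F\|=1$. The same two propositions show that
\[
F=\kappa\,s_L(E_0)+o(1),\quad |\kappa|\geq c,\qquad \limsup_{\varepsilon\downarrow0}\big|g\big((\lambda+i\varepsilon)/L^2\big)\big|\geq cL^2 .
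\]
By \eqref{g}, $|\lambda/L^2-\mu_0|\leq Ce^{-cL^2}$, so $\omega-L\Omega(E_0)\to0$. Hence for large $\lambda$ there is a resonance $(L-1,E_*)$, and
\[
\omega\,(E_0-E_*)\to\zeta:=\Omega(E_0)^2/|\Omega'(E_0)| .
\]
As $(F,s_{L-1}(E_*))=0$, we conclude that $(s_L(E_0),s_{L-1}(E_*))\to0$.

We now compute this limit directly. For $0\leq x<R$ put
\begin{equation}\label{phi}
\tau(x,E):=\int_0^x\frac{dx'}{\sqrt{2(E-U(x'))}},\qquad \phi(x):=-\partial_E\tau(x,E_0)=\int_0^x\frac{dx'}{(2(E_0-U(x')))^{3/2}} .
\end{equation}
Since $\theta(x,E)=\Omega(E)\tau(x,E)$, we have, locally uniformly on $[0,R)$,
\[
s_L(E_0)=\sin\big(\omega\tau(x,E_0)\big)+o(1),\qquad s_{L-1}(E_*)=\sin\big(\omega\tau(x,E_0)+\zeta\phi(x)\big)+o(1).
\]
By the Riemann-Lebesgue lemma, $(s_L(E_0),s_{L-1}(E_*))\to\int_0^R\cos(\zeta\phi(x))\,dx$. This integral is strictly positive by Proposition \ref{pos}, a contradiction.

\emph{Step 2. A bounded interval carries a finite multiplicity.} Otherwise there are mutually orthogonal real eigenfunctions $u^j$ whose eigenvalues $\lambda_j$ converge monotonically to some $\lambda$. Put $F_j:=B^*u^j$ and $b^j_l(E):=\frac\Omega\pi(F_j,s_l(E))$. We discard finitely many $j$ whenever convenient.

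The modes whose band does not contain $\lambda$ contribute at most $C\|F_j\|$ to $\|u^j\|_{\cH^1}$. Let $l$ be one of the finitely many other modes, and suppose that $\lambda_j>l^2\mu_0$. Then there is $E_j\in[0,E_0)$ with
\[
b^j_l(E_j)=0,\qquad |l^2\Omega(E)^2-\lambda_j|\geq c|E-E_j| .
\]
Indeed, take the resonant energy if $\lambda_j<l^2\mu_1$, and $E_j=0$ otherwise. By \eqref{ul}, the classical Hardy inequality and Proposition \ref{sl}(c), $\|u^j_l\|_{L^2}\leq C\|F_j\|_X$.

This covers all modes, unless $\lambda=L^2\mu_0$ for some $L$ and $\lambda_j\leq\lambda_{j+1}\leq\lambda$. In that case choose the sign of $u^j$ so that $b^j_L(E_0)\geq0$, and write
\[
u^j=p^j+r^j,\qquad p^j:=p_j(E)\sin L\theta,\qquad p_j(E):=\frac{b^j_L(E_0)}{L^2\Omega(E)^2-\lambda_j}\geq0,\qquad m_j:=(p^j,\sin L\theta).
\]
The denominator is at least $c(E_0-E)$, so $\|r^j_L\|_{L^\infty}\leq C\|F_j\|_X$ by Proposition \ref{sl}(c). In particular $p^j\in\cH$. The function $p_j$ is nondecreasing, so $p_j\leq Cm_j$ on $[0,E_0/2]$. Also $\|s_L(E)\|_X\leq CE^{-1/8}$. If there is no such $L$, put $p^j:=0$, $m_j:=0$ and $r^j:=u^j$. In either case
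\begin{equation}\label{pr}
\|r^j\|_{\cH^1}\leq C\|F_j\|_X,\quad \|B^*p^j\|_X\leq Cm_j,\quad |(p^i,r^j)|\leq Cm_i\|F_j\|_X,\quad (p^i,p^j)\geq0 .
\end{equation}
Normalize by $m_j+\|F_j\|_X=1$. Along a subsequence $m_j\to m$ and $r^j\rightharpoonup r^\infty$ weakly in $\cH^1$.

Suppose that $m=0$. By \eqref{pr} and Proposition \ref{basic}(a), $\|B^*r^\infty\|_X=\lim\|F_j\|_X=1$. On the other hand, $(u^i,u^j)=0$ and \eqref{pr} give $(r^i,r^j)\leq C(m_i+m_j)$ for $i\neq j$. Letting $j\to\infty$ and then $i\to\infty$, we get $r^\infty=0$, a contradiction.

Suppose that $m>0$. Orthogonality and \eqref{pr} give $(p^i,p^j)\leq C$ for $i\neq j$. For $i<j$ both $p_i$ and $p_j/p_i$ are nondecreasing in $E$. Chebyshev's integral inequality for the measure $2\pi wp_i\Omega^{-1}dE$, whose mass is $m_i$, gives
\[
\|p^i\|^2\,m_j\leq m_i\,(p^i,p^j).
\]
Hence $u^j$ is bounded in $\cH^1$. Being orthogonal in $\cH$, it tends weakly to zero. Then $F_j\to0$ in $X$, so $r^j\to0$, and $m_j=(u^j-r^j,\sin L\theta)\to0$. This contradiction completes the proof.
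\end{proof}

\subsection{The continuous spectrum of the Antonov operator}
\begin{theorem}\label{nosc}
For every polytrope with $k\geq1$ and every King steady state, $\sigma_{\rm sc}(\cA)=\emptyset$. The subspace $\cH_{\rm ac}(\cA)$ has finite codimension, and $\sigma_{\rm ac}(\cA)=\bigcup_l[l^2\mu_0,l^2\mu_1]$.
\end{theorem}
\begin{proof}
Let $S$ be the union of $\cT$ and the eigenvalues of $\cA$. It is closed and countable. By Propositions \ref{lap} and \ref{bs}, $I-Q(\lambda+i0)$ is invertible for $\lambda\notin S$. Hence
\[
B^*(\cA-z)^{-1}B=(I-Q(z))^{-1}Q(z)
\]
is continuous up to $\R\setminus S$. By Stone's formula the spectral measure of each vector $BF$ is absolutely continuous on $\R\setminus S$, and so it has no singular continuous part. Thus $B^*$ vanishes on the reducing subspace $\cH_{\rm sc}(\cA)$. For $u$ in this subspace the resolvent equation gives $(\cA-z)^{-1}u=(\cA_0-z)^{-1}u$. The spectral measure of $u$ is then absolutely continuous, and $u=0$. The other statements follow from Theorem \ref{finite} and Weyl's theorem, since $BB^*$ is $\cA_0$-compact.
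\end{proof}

\section{Polytropes without oscillating modes}\label{vir}
In this section the steady state is a polytrope, and
\[
n:=k+\tfrac12,\qquad h(E):=-\frac{Ew'(E)}{w(E)}=\frac{(k-1)E}{E_0-E}.
\]

\subsection{The virial identity}
\begin{proposition}\label{virial}
Let $k>2$, and let $u$ be a real eigenfunction of $\cA$ with eigenvalue $\lambda$. Put $q:=\cD u$ and $F:=B^*u$. Then
\begin{equation}\label{vid}
\iint wM(q^2+\lambda u^2)+\int_{-R}^R(3+M)F^2\,dx=2\iint wh\,vFu .
\end{equation}
\end{proposition}
\begin{proof}
Let $\psi(x):=\int_0^xF$, which is $C^1$, and let $J(E):=\oint vFu$. Suppose that $E\in(0,E_0)$ is not a resonant energy. Then $u(E,\cdot)$ is the unique odd, $\pi$-periodic function of $\alpha$ that solves $-\cD^2u-\lambda u=\cD\psi$. It is the critical point, among such functions in $H^1$, of
\[
\mathcal I(E,u):=\int_0^{2\pi}\Big(a\,(\partial_\alpha u)^2-\frac{\lambda u^2}{a}+2\psi\,\partial_\alpha u\Big)d\alpha ,
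\]
and the critical value is $-J(E)$. At fixed $\alpha$, \eqref{ids} gives $2E\partial_Ea=-Ma$ and $2E\partial_E\psi=\xi F$. The critical point is nondegenerate, so it is $C^1$ in $E$, and $-J'=\partial_E\mathcal I$. This means that
\begin{equation}\label{Jp}
2EJ'(E)=\oint M(q^2+\lambda u^2)-2\oint\xi Fq .
\end{equation}
By \eqref{B} and \eqref{ul}, $J=\frac{2\Omega}\pi\sum_l(F,s_l)^2/(l^2\Omega^2-\lambda)$. At a resonance $(F,s_l)$ vanishes and is Lipschitz. Therefore $J$ is continuous across the finitely many resonant energies.

Multiply \eqref{Jp} by $w$, which makes the right side integrable, and integrate by parts on $(0,E_0)$. We have $|J|\leq C(\oint u^2)^{1/2}$ and, as $k>2$, $\int w(E_0-E)^{-2}dE<\infty$. Hence $w|J|/(E_0-E)$ is integrable, and the boundary term $EwJ$ tends to zero along suitable sequences $E\to0$ and $E\to E_0$. Since $(Ew)'=w(1-h)$ and $\int wJ\,dE=(BF,u)=\|F\|^2$, we obtain
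\[
-2\|F\|^2+2\iint wh\,vFu=\iint wM(q^2+\lambda u^2)-2\iint w\xi Fq .
\]
By Proposition \ref{basic}(a) and \eqref{ids}, $-2\iint w\xi Fq=-2\int\xi FF'\,dx=\int(1+M)F^2dx$.
\end{proof}

\subsection{Pointwise estimates}
The weight $M$ in \eqref{vid} vanishes at $x=0$. We shall spread it along the orbits by adding a derivative $\cD\sigma$. For $0<|x|<R$ and $U\leq E<E_0$ define
\begin{gather*}
y:=\frac{nU}{E_0-U},\qquad \eta:=\frac{nE}{E_0-E}\geq y,\qquad V(E):=\frac{\eta}{2(2+\eta)},\qquad \gamma(E):=\frac{V(E)}{E},\\
\sigma:=\tfrac12\gamma v\xi,\qquad p:=M+\cD\sigma,\qquad b:=y+\tfrac12,\qquad \Lambda:=\tfrac{11}2+\tfrac{11}6y+\tfrac13y^2 .
\end{gather*}
At fixed $x$, let $\langle\,\cdot\,\rangle$ denote the mean with respect to the probability measure $\varrho^{-1}wv^2dv$.

\begin{proposition}\label{point}
Let $k\geq5/2$, that is, $n\geq3$. Then:
\begin{enumerate}
\item[\rm(a)] $p\geq V$ and $\br\,\sigma^2\leq\frac3{10}(p-V)$.
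\item[\rm(b)] The weight $r$ of \eqref{hardy} satisfies $2Vr\geq\varrho\Lambda\,\eta/(3+\eta)$.
\item[\rm(c)] The function $W:=(h+b+V/2)^2(1+3/\eta)$ satisfies
$\langle W\rangle<\Lambda\big(3+M+2b-\tfrac3{10}(1-M)\big)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $m:=M/(1-M)$. Since $\varrho(s)=c(E_0-s)^n$ and $(1+t/n)^n$ increases with $n$,
\begin{equation}\label{m}
1+m=\frac\br\varrho=\int_0^1\Big(1+\frac{ty}n\Big)^ndt\geq\int_0^1\Big(1+\frac{ty}3\Big)^3dt=1+\frac y2+\frac{y^2}9+\frac{y^3}{108}.
\end{equation}

(a) We have $1/\gamma(E)=2E+4(E_0-E)/n$. By \eqref{m}, $1/M\leq1+2/y$, and so
\begin{equation}\label{UM}
\frac{2U}M\leq2U+\frac4n(E_0-U)=\frac1{\gamma(E)}-\Big(2-\frac4n\Big)(E-U)\leq\frac1{\gamma(E)} .
\end{equation}
By \eqref{ids}, $\cD(v\xi)=2(E-U)(1+M)-2U$. Hence
\[
p-V=\gamma M\Big(\frac1\gamma+E-U-\frac{2U}M\Big)\geq\Big(3-\frac4n\Big)\gamma M(E-U)\geq\frac53\gamma M(E-U).
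\]
By \eqref{ids} and \eqref{UM}, $\br\sigma^2=\gamma^2U(E-U)\leq\frac12\gamma M(E-U)$. This proves (a).

(b) We have $(E-U)/U=n(\eta-y)/(y(n+\eta))\geq3(\eta-y)/(y(3+\eta))$. Therefore
\[
(3+\eta)\frac r\varrho=(3+\eta)\Big(4+3m+m\frac{E-U}U\Big)\geq(3+\eta)(4+3m)+\frac{3m}y(\eta-y).
\]
We must show that the right side is at least $(2+\eta)\Lambda$ for $\eta\geq y$. Both expressions are affine in $\eta$. By \eqref{m} the slopes satisfy $4+3m+3m/y\geq\Lambda$. At $\eta=y$, again by \eqref{m},
\[
(3+y)(4+3m)-(2+y)\Lambda\geq1-\tfrac23y+\tfrac1{12}y^3>0,
\]
because $\frac12+\frac12+\frac1{12}y^3\geq3y/48^{1/3}>\frac34y$. This proves (b).

(c) Put $\nu:=1/n\in(0,\frac13]$ and $\kappa:=(k-1)/n=1-\frac32\nu\geq\frac12$, so that $h=\kappa\eta$. The variable $\beta:=(E-U)/(E_0-U)$ has density proportional to $\beta^{1/2}(1-\beta)^{k-1}$ on $(0,1)$. Moreover $\eta=y+(n+y)Z$ with $Z:=\beta/(1-\beta)$. Euler's beta integral gives
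\[
\langle Z\rangle=\frac{3}{2(k-1)},\qquad\langle Z^2\rangle=\frac{15}{4(k-1)(k-2)},\qquad\langle1/Z\rangle=2k .
\]
It follows that
\begin{equation}\label{mom}
\langle h\rangle=y+\frac32,\qquad\langle h^2\rangle-\langle h\rangle^2=\frac{3(1+\nu y)^2}{2-5\nu},\qquad\Big\langle\frac1\eta\Big\rangle\leq\frac{2k}{2ky+n+y}=\frac{1-\nu/2}{b}.
\end{equation}
The inequality is Jensen's, as $1/\eta$ is a concave function of $1/Z$. Expanding $W$,
\[
W=(h+b)^2+3\kappa(h+2b)+\frac{3b^2}\eta+\frac{h+b}2+\frac\kappa2+\frac{b-2\kappa}{2(2+\eta)}+\frac{\eta(3+\eta)}{16(2+\eta)^2}.
\]
The last term is at most $1/16$. The one before it is at most $(y-\frac12)_+/(4+2y)\leq y/10$. By \eqref{mom},
\begin{align*}
\langle W\rangle\leq{}&(2y+2)^2+\frac{3(1+\nu y)^2}{2-5\nu}+3\Big(1-\frac{3\nu}2\Big)\Big(3y+\frac52\Big)+3\Big(1-\frac\nu2\Big)\Big(y+\frac12\Big)\\
&+(y+1)+\frac12\Big(1-\frac{3\nu}2\Big)+\frac y{10}+\frac1{16}.
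\end{align*}
The right side is convex in $\nu\in[0,\frac13]$. Its value at $\nu=0$ is $4y^2+\frac{211}{10}y+\frac{257}{16}$. Its value at $\nu=\frac13$ is larger, and gives
\[
\langle W\rangle\leq5y^2+\tfrac{221}{10}y+\tfrac{309}{16}.
\]
By \eqref{m}, $\Lambda\leq\frac{11}2(1+m)$. Hence the right side of (c) is
\[
\Lambda\Big(2y+5-\frac{13}{10(1+m)}\Big)\geq\Lambda(2y+5)-\tfrac{143}{20}=\tfrac23y^3+\tfrac{16}3y^2+\tfrac{121}6y+\tfrac{407}{20}.
\]
The difference of the two bounds is $\frac23y^3+\frac13y^2-\frac{29}{15}y+\frac{83}{80}$. The convex function $\frac23y^3+\frac13y^2$ lies above its tangent at $y=\frac56$, which is $\frac{35}{18}y-\frac{325}{324}$. Since $\frac{35}{18}>\frac{29}{15}$ and $\frac{83}{80}>\frac{325}{324}$, the difference is positive.
\end{proof}

\subsection{Absence of eigenvalues}
\begin{theorem}\label{noeig}
For every polytrope with $k\geq5/2$, of any mass, $\cA$ has no eigenvalues. Consequently $\cH_{\rm ac}(\cA)=\cH$.
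\end{theorem}
\begin{proof}
Let $u,\lambda,q,F$ be as in Proposition \ref{virial}. By Proposition \ref{basic}(c), $\lambda>0$. From $\cD q=-\lambda u-vF$ we get $\cD(q^2+\lambda u^2)=-2vFq$ and $\cD(uq)=q^2-\lambda u^2-vFu$. Integration along the orbits gives
\[
\iint w\,(\cD\sigma)(q^2+\lambda u^2)=2\iint w\sigma vFq,\qquad \iint wV(q^2-\lambda u^2)=\iint wVvFu .
\]
Since $b$ depends only on $x$, we also have $2\int bF^2dx=2\iint wb\,vFu$. This integral converges because $b\leq\eta+\frac12$ and $\iint w\eta^2<\infty$. Adding these three identities to \eqref{vid},
\begin{multline}\label{sum}
\iint w\big[(p-V)(q^2+\lambda u^2)+2Vq^2\big]+\int(3+M+2b)F^2dx\\
=2\iint w\sigma vFq+2\iint w\Big(h+b+\frac V2\Big)vFu .
\end{multline}
By Proposition \ref{point}(a) and (b),
\[
2\sigma vFq\leq(p-V)q^2+\frac{3}{10\,\br}v^2F^2,\qquad 2\Big(h+b+\frac V2\Big)vFu\leq2Vru^2+\frac{W}{\varrho\Lambda}v^2F^2 .
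\]
As $V$ is constant on the orbits, \eqref{hardy} gives $\iint wVru^2\leq\iint wVq^2$. Also $(p-V)\lambda u^2\geq0$ and $\int wv^2dv=\varrho=(1-M)\br$. Thus \eqref{sum} implies
\[
\int_{-R}^R\Big(3+M+2b-\frac3{10}(1-M)-\frac{\langle W\rangle}\Lambda\Big)F^2\,dx\leq0 .
\]
By Proposition \ref{point}(c), $F=0$, which contradicts Proposition \ref{bs}(a). The last statement follows from Theorem \ref{nosc}.
\end{proof}

\section{Steady states with oscillating modes}\label{osc}
One might hope that $\sigma_{\rm sing}(\cA)\cap\sigma_{\rm ac}(\cA)$ is always empty, and, in view of \cite{hrss}, that there are no eigenvalues for any $k>1$. Both statements are false. Part (b) below is a simple perturbation of the argument in \cite[Section 8.2]{hrs}.

\begin{theorem}\label{examples}
{\rm(a)} There is a King steady state for which $\mu_1$, the upper edge of the first band of $\sigma_{\rm ac}(\cA)$, is an eigenvalue of $\cA$.

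{\rm(b)} There is $k_1>1$ such that, for all polytropes with $1\leq k<k_1$, $\cA$ has an eigenvalue below $\mu_0$.
\end{theorem}
\begin{proof}
To compare different steady states we extend functions by zero and regard $Q$ as an operator on $L^2(\R)$. The functions $\Omega$, $\Omega'$ and $s_l$ depend continuously on $E_0$ and $k$.

(a) We vary $E_0$. As $E_0\to0$ we have $\br(E_0)/\varrho(0)\to2/5$. Since $\mu_0\geq4\br(E_0)$, it follows that $4\mu_0-\mu_1>2\varrho(0)$ for small $E_0$. On the other hand, $\varphi(E+s)\leq e^{-s}\varphi(E)$ for $s\geq0$. Hence $\br(s)\leq\varrho(0)/s$ and $T(E_0)/T(0)\geq\frac2\pi\sqrt{E_0}$, so $4\mu_0<\mu_1$ for large $E_0$. Let $E_0^*$ be the smallest value at which $4\mu_0=\mu_1$, that is, at which the gap between the first two bands closes.

For $0<E_0<E_0^*$ we have $\mu_1\notin\cT$. At $z=\mu_1$ the integrals in \eqref{Q} converge in norm, since for $l=1$ the integrand is $O(E^{-1/2})$. Their sum $Q(\mu_1)=Q(\mu_1\pm i0)$ is compact and selfadjoint. By dominated convergence it is norm continuous in $E_0$. Moreover, $Q_1(\mu_1)\leq0$ and $Q_l(\mu_1)\geq0$ for $l\geq2$. For small $E_0$,
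\[
Q(\mu_1)\leq\sum_{l\geq2}Q_l(\mu_1)\leq\frac{\|B\|^2}{4\mu_0-\mu_1}<\frac12 .
\]
Now let $E_0\uparrow E_0^*$, and let $F:=s_2(E_0^*)$, computed for the limiting steady state. The operator $Q_1(\mu_1)$ stays bounded. The integrand of $(Q_2(\mu_1)F,F)$ converges to a function that exceeds $c/(E_0^*-E)$ near $E_0^*$. By Fatou's lemma $(Q(\mu_1)F,F)\to\infty$. Therefore the top of the spectrum of $Q(\mu_1)$ equals $1$ for some $E_0\in(0,E_0^*)$. By Proposition \ref{bs}(b), $\mu_1$ is then an eigenvalue of $\cA$.

(b) A change of $E_0$ amounts to a rescaling of $x$ and $v$ that multiplies $\cA$ by a constant, so we take $E_0=1$. For $k=1$ and $F:=s_1(E_0)$ we have $(Q_1(\lambda)F,F)\to\infty$ as $\lambda\uparrow\mu_0$. Fix $\lambda$ with $\lambda<\mu_0$ and $(Q_1(\lambda)F,F)>\|F\|^2$. Both inequalities persist for $k$ near $1$, with the same $F$. Below $\mu_0$ all the $Q_l$ are nonnegative, so $\|Q(\lambda)\|>1$. As $\|Q(\lambda')\|\to0$ for $\lambda'\to-\infty$, there is $\lambda'<\lambda$ for which $1$ is an eigenvalue of $Q(\lambda')$. We conclude by Proposition \ref{bs}(b).
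\end{proof}

\section{Landau damping and large time dynamics}\label{lan}
We first combine our spectral results with the compactness argument of \cite[Section 6]{we}.

\begin{theorem}\label{damping}
Consider any steady state \eqref{models}. Let $u^1,\dots,u^N$ be a basis of eigenvectors of the point subspace of $\cA$, with eigenvalues $\omega_j^2$. For every solution of \eqref{lin} with $f(0)\in L^2_w$ there are constants $a_j,b_j$ such that
\[
F(t)=F_\st+\sum_{j=1}^N(a_j\cos\omega_jt+b_j\sin\omega_jt)\,B^*u^j+F_{\rm d}(t),\qquad\lim_{t\to\pm\infty}\|F_{\rm d}(t)\|_{L^\infty}=0 .
\]
If $\cD f(0)\in L^2_w$, then also $\|\partial_tF_{\rm d}(t)\|_{L^\infty}\to0$. For polytropes with $k\geq5/2$ we have $N=0$.
\end{theorem}
\begin{proof}
Decompose $u$ in \eqref{wave} by Theorems \ref{finite} and \ref{nosc}, and put $F_{\rm d}:=B^*u_{\rm ac}$. By the Riemann-Lebesgue lemma $\cA^{1/2}u_{\rm ac}(t)$ tends weakly to zero. By Proposition \ref{basic}, $B^*\cA^{-1/2}$ is compact from $\cH$ into $X\subset L^\infty$. If $\cD f(0)\in L^2_w$, the same argument applies to $\partial_tu$. The last statement is Theorem \ref{noeig}.
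\end{proof}

The potential of the damped part is $\int_{-R}^xF_{\rm d}$, so it inherits the decay of $F_{\rm d}$, uniformly in $x$. Note also that for $k\geq5/2$ the wave operators of \cite[Theorem 5.2]{we}, which are isometries onto $\cH_{\rm ac}(\cA)$, are unitary.

We turn to the rate. Let $S(t):=\cA_0^{-1/2}\sin(t\cA_0^{1/2})$, and let $u^0$ solve $\partial_t^2u^0+\cA_0u^0=0$ with the same data as $u$. For $k\geq5/2$ we have $F_{\rm d}=F-F_\st=B^*u$, and Duhamel's formula gives
\begin{equation}\label{volt}
F_{\rm d}(t)=F^0(t)+\int_0^tK(t-s)F_{\rm d}(s)\,ds,\qquad F^0:=B^*u^0,\quad K(t):=B^*S(t)B .
\end{equation}

\begin{proposition}\label{free}
Let $k\geq5/2$ and $t\geq0$. Then
\[
\|K(t)\|\leq C(1+t)^{-3/2},\qquad\|F^0(t)\|\leq C(1+t)^{-3/2}\|f(0)\|_{C^2(\overline\Sigma)} .
\]
\end{proposition}
\begin{proof}
Both functions are bounded and norm continuous, so let $t\geq1$. Let $x,x'\in(0,R)$, $\theta=\theta(x,E)$, $\theta'=\theta(x',E)$ and $s:=\max(U(x),U(x'))$. By \eqref{B}, $K(t)$ is the limit as $N\to\infty$ of the operators on $L^2(0,R)$ with kernels
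\[
\frac4\pi\int_s^{E_0}w\sum_{l\leq N}\frac{\sin l\Omega t\,\sin l\theta\,\sin l\theta'}{l}\,dE=-\frac1\pi\sum_{\epsilon,\epsilon'=\pm1}\epsilon\epsilon'\int_s^{E_0}w\,\Psi_N(\Omega t+\epsilon\theta+\epsilon'\theta')\,dE .
\]
Here $\Psi_N(\vartheta):=\sum_{l\leq N}l^{-1}\sin l\vartheta$ is bounded uniformly in $N$. Since $k\geq5/2$, $|w''|\leq C(E_0-E)^{-1/2}$. By \eqref{dtheta}, Proposition \ref{oscint} applies with $d=0$. At $E=s$ one of $\theta,\theta'$ equals $\pi$, so the four boundary terms cancel in pairs. The kernels are therefore bounded by $Ct^{-3/2}s^{-1/2}\leq Ct^{-3/2}/\max(x,x')$. By Hardy's inequality the kernel $1/\max(x,x')$ is bounded on $L^2(0,R)$. This proves the first estimate.

Let $\|f(0)\|_{C^2}=1$ and $\psi:=\int_0^xF_\st$, which is $C^1$. Stationarity means that $\cD(f_\st+\psi)=0$, so $f_\st=\overline{f(0)}+\overline\psi-\psi$. This function is bounded and continuous, and hence so is $\psi''=\int wf_\st\,dv$. Thus
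\[
f_1:=f(0)-f_\st=f_2-\overline{f_2},\qquad f_2:=f(0)+\psi,\qquad\|f_2\|_{C^2}\leq C .
\]
The angle $\alpha$ is a $C^2$ function of $(E,\theta)$, and $(x,v)$ is a $C^2$ function of $\sqrt{2E}\,(\sin\alpha,\cos\alpha)$. It follows that, at fixed $\theta$, $|\partial_E^jf_1|\leq CE^{1/2-j}$ for $j=0,1,2$.

The function $\cD u^0-\partial_tu^0$ solves the free transport equation, so it equals $f_1(E,\theta-\Omega t)$. Its field is $F^0$, and $F^0(t,R)=0$. The part of an orbit to the right of $x>0$ is the arc from $\theta(x,E)$ to $2\pi-\theta(x,E)$. Let $f_3$ be the primitive of $f_1$ in $\theta$ with mean zero, and put $G(E,\vartheta):=w\,\Omega^{-1}f_3(E,-\vartheta)$. Then
\[
F^0(t,x)=\int_{U(x)}^{E_0}\big[G(E,\Omega t-\theta(x,E))-G(E,\Omega t+\theta(x,E))\big]dE .
\]
We apply Proposition \ref{oscint} with $d=1/2$. The boundary terms cancel again, and $|F^0(t,x)|\leq Ct^{-3/2}$.
\end{proof}

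We use the Paley-Wiener theorem for operator valued kernels, in the following form \cite{gr}, \cite[Section 0]{pr}. Let $K$ be a norm continuous, integrable function on $[0,\infty)$ with values in the bounded operators on a Banach space. Suppose that $I-\int_0^\infty e^{-\zeta t}K(t)\,dt$ is invertible for all $\operatorname{Re}\zeta\geq0$. Then there is an integrable kernel $\mathcal R$ such that the solution of $Y=Y_0+K*Y$ is $Y=Y_0+\mathcal R*Y_0$.

\begin{theorem}\label{rate}
Consider a polytrope with $k\geq5/2$, and let $f$ solve \eqref{lin}.
\begin{enumerate}
\item[\rm(a)] If $f(0)\in C^2(\overline\Sigma)$, then for all $t\in\R$,
\[
\|F(t)-F_\st\|_{L^2(-R,R)}\leq C(1+|t|)^{-3/2}\|f(0)\|_{C^2(\overline\Sigma)} .
\]
\item[\rm(b)] If $f(0)\in L^2_w$ and $f$ is not stationary, then $\limsup_{t\to\infty}t^{3/2}\|F(t)-F_\st\|_{L^2(-R,R)}>0$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) By the symmetry $(t,v)\mapsto(-t,-v)$ we may take $t\geq0$. The Laplace transform of $K$ is $Q(-\zeta^2)$ for $\operatorname{Re}\zeta>0$. There $I-Q(-\zeta^2)$ is invertible, as otherwise $-\zeta^2$ would be an eigenvalue of the positive operator $\cA$. On $\operatorname{Re}\zeta=0$ the transform is a boundary value of $Q$, and invertibility follows from Proposition \ref{bs}(b) and Theorem \ref{noeig}. So the Paley-Wiener theorem applies.

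For $0<\delta<1$ let $m(t):=(1+\delta t)^{3/2}$ and $Y:=mF_{\rm d}$. By \eqref{volt},
\[
Y(t)-(K*Y)(t)=m(t)F^0(t)+\int_0^t\Big(\frac{m(t)}{m(s)}-1\Big)K(t-s)Y(s)\,ds .
\]
We claim that $\int_0^t(m(t)/m(s)-1)\|K(t-s)\|\,ds\leq C\sqrt\delta$. If $s\geq t/2$, or if $\delta t\leq1$, the first factor is at most $C\min(1,\delta(t-s))$, and Proposition \ref{free} gives the bound. If $\delta t>1$, the part $s\leq t/2$ is at most $Ct^{-3/2}(\delta t)^{3/2}\int_0^\infty ds/m(s)\leq C\sqrt\delta$. This proves the claim. Hence, for every $t_1>0$,
\[
\sup_{[0,t_1]}\|Y\|\leq C\|f(0)\|_{C^2}+C\sqrt\delta\,\sup_{[0,t_1]}\|Y\| ,
\]
with $C$ independent of $t_1$ and $\delta$. Fixing a small $\delta$ proves (a).

(b) Suppose that $\|F_{\rm d}(t)\|=o(t^{-3/2})$ as $t\to\infty$. Then
\[
u^\infty(t):=u(t)-\int_t^\infty S(s-t)BF_{\rm d}(s)\,ds
\]
solves $\partial_t^2u^\infty+\cA_0u^\infty=0$, and $u-u^\infty$ tends to zero in the energy norm. We show that $u^\infty=0$. Then the conserved energy $\|\partial_tu\|^2+\|\cA^{1/2}u\|^2$ vanishes, and $f=f_\st$.

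As $K$ is integrable, $F^\infty:=B^*u^\infty$ is $o(t^{-3/2})$ in $\cG$ as $t\to\infty$. It is bounded on $\R$. Write $u^\infty_l=c_le^{il\Omega t}+c_{-l}e^{-il\Omega t}$, so that
\[
F^\infty(t)=2\sum_{l\neq0}\int_0^{E_0}w\,c_l(E)\,e^{il\Omega(E)t}s_{|l|}(E)\,dE .
\]
Fix $j\neq0$. Convolve in $t$ with a Schwartz function whose Fourier transform has compact support and equals $1$ on the range of $j\Omega$. This preserves $c_j$ and the decay, so we may assume that the sum is finite. For $\chi\in C_0^\infty(0,E_0)$,
\begin{equation}\label{test}
t^{3/2}\int_0^RF^\infty(t,x)\,\chi(U)\,U'e^{-ij\Omega(U)t}dx=2\sum_l\int_0^{E_0}w\,c_l\,e^{i(l-j)\Omega(E)t}I_l(t,E)\,dE,
\end{equation}
where, in the variable $s=U(x)$,
\[
I_l(t,E):=t^{3/2}\int_0^E\chi(s)\sin(|l|\theta)\,e^{-ij(\Omega(s)-\Omega(E))t}\,ds .
\]
For $E<E_0$ and $\alpha$ near $\pi/2$, $\pi-\Theta(E,\alpha)$ is a smooth odd function of $\cos\alpha=\sqrt{(E-s)/E}$, with nonzero derivative. Hence $\sin(|l|\theta)=\sqrt{E-s}\,A_l(s,E)$ with $A_l(E,E)\neq0$. The $s$-derivatives of $A_l$ are bounded for $s\in\operatorname{supp}\chi$ and $s\leq E\leq E_0$, because $\br$ is smooth on $[0,E_0)$. The endpoint expansion of Fourier integrals \cite[Section 2.8]{er} shows that $I_l$ is uniformly bounded for $t\geq1$, and that
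\[
\lim_{t\to\infty}I_l(t,E)=\Gamma(3/2)\,\big(-ij\Omega'(E)\big)^{-3/2}A_l(E,E)\,\chi(E).
\]
The left side of \eqref{test} tends to zero. By dominated convergence and the Riemann-Lebesgue lemma, so do the terms with $l\neq j$. Thus $\int wc_j|\Omega'|^{-3/2}A_j(E,E)\chi\,dE=0$ for every $\chi$, and $c_j=0$. As $j$ is arbitrary, $u^\infty=0$.
\end{proof}

\section{Conclusions}\label{concl}
For all plane-symmetric polytropes with $k\geq1$ and all King steady states, the only obstruction to linear Landau damping is a finite number of oscillating modes. For polytropes with $k\geq5/2$ there is no obstruction, and the force of a smooth nonstationary perturbation relaxes at exactly the rate $t^{-3/2}$. Oscillating modes exist for $k$ close to $1$, and for a suitable King state one of them sits at an edge of the absolutely continuous spectrum.

Two questions remain open. We have not determined the supremum of the exponents $k$ for which an oscillating mode exists. Theorems \ref{noeig} and \ref{examples} place it in $(1,5/2]$, and we do not expect the value $5/2$ to be optimal. Also, for the King states and for $1\leq k<5/2$, we do not know whether one of the finitely many eigenvalues can lie in the interior of the absolutely continuous spectrum.

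\appendix
\section{Appendix}
We first prove the positivity used in Step 1 of Theorem \ref{finite}.

\begin{proposition}\label{pos}
For the polytropes with $k=1$ and for the King steady states, the function $\phi$ of \eqref{phi} satisfies $\int_0^R\cos(\zeta\phi(x))\,dx>0$ for every $\zeta\in\R$.
\end{proposition}
\begin{proof}
The odd extension of $\phi$ maps $(-R,R)$ onto $\R$. Regard $z:=(2(E_0-U))^{-1/2}$ as an even function of $\phi$. Then $dx/d\phi=z^{-3}$, $dz/d\phi=U'(x)$, and
\[
\frac{d^2z}{d\phi^2}=H(z):=z^{-3}\varrho\Big(E_0-\frac1{2z^2}\Big)=\sum_{j\geq1}d_jz^{-2j-4},\qquad d_j\geq0 .
\]
In particular $z\geq c(1+|\phi|)$. The function $H$ is positive, bounded and Lipschitz on $[z(0),\infty)$. So $z$ is the pointwise limit of the Picard iterates
\[
z_0:=z(0),\qquad z_{m+1}(\phi):=z(0)+\int_0^\phi(\phi-\phi')H(z_m(\phi'))\,d\phi' .
\]
We claim that $e^{-sz_m}$ is a positive definite function of $\phi$ for all $s>0$. This is clear for $m=0$. Suppose that it holds for $m$. By the formula $z^{-\beta}=\Gamma(\beta)^{-1}\int_0^\infty s^{\beta-1}e^{-sz}ds$, the even continuous function $H(z_m)$ is positive definite. By Bochner's theorem $H(z_m(\phi))=\int\cos(\zeta\phi)\,d\nu(\zeta)$ with a finite positive measure $\nu$. Then
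\[
z_{m+1}(\phi)=z(0)+\int\frac{1-\cos\zeta\phi}{\zeta^2}\,d\nu(\zeta),
\]
and $e^{-sz_{m+1}}$ is positive definite by the L\'evy-Khintchine formula. This proves the claim.

It follows that $e^{-sz}$ is positive definite. It also decays exponentially. Its Fourier transform $\Pi_s$ is therefore nonnegative, real analytic and not identically zero. Hence $2\pi\Pi_s=\Pi_{s/2}*\Pi_{s/2}$ is positive everywhere. Finally,
\[
\int_0^R\cos(\zeta\phi)\,dx=\frac12\int_\R z^{-3}\cos(\zeta\phi)\,d\phi=\frac14\int_0^\infty s^2\,\Pi_s(\zeta)\,ds>0 .\qedhere
\]
\end{proof}

The next estimate was used in Proposition \ref{free}. If $G(E,\vartheta)$ is $2\pi$-periodic with mean zero in $\vartheta$, we denote by $G_1$ its primitive in $\vartheta$ with mean zero.

\begin{proposition}\label{oscint}
Let $k\geq5/2$, $d\in\{0,\frac12\}$, $0<s<E_0$ and $t\geq1$. Let $G(E,\vartheta)$ be continuous, $2\pi$-periodic with mean zero in $\vartheta$, and zero at $E=E_0$. Suppose that for $0<E<E_0$ it has two continuous $E$-derivatives, and that
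\[
|G|\leq C_0E^d,\qquad|\partial_EG|\leq C_0E^{d-1},\qquad|\partial_E^2G|\leq C_0\big(E^{d-2}+(E_0-E)^{-1/2}\big).
\]
Let $\beta\in C[s,E_0]\cap C^2(s,E_0]$ satisfy $|\beta'|+(E-s)|\beta''|\leq C_0(E(E-s))^{-1/2}$, and put $\Phi:=t\Omega+\beta$. Then
\[
\Big|\int_s^{E_0}G(E,\Phi(E))\,dE+\frac{G_1(s,\Phi(s))}{t\,\Omega'(s)}\Big|\leq Ct^{-3/2}s^{d-1/2},
\]
where $C$ depends only on $C_0$ and the steady state.
\end{proposition}
\begin{proof}
Put $H:=\partial_E(G_1/\Omega')+\beta'G/\Omega'$. This function is periodic with mean zero in $\vartheta$, and
\[
\frac d{dE}\,\frac{G_1(E,\Phi)}{\Omega'}=tG(E,\Phi)+H(E,\Phi).
\]
So we must show that $|\int_s^{E_0}H(E,\Phi)\,dE|\leq Cs^{d-1/2}t^{-1/2}$. Since $\Omega\in C^3$, the hypotheses give
\[
|H|\leq Cs^{d-1/2}(E-s)^{-1/2},\qquad|\partial_EH|\leq Cs^{d-1/2}\big((E-s)^{-3/2}+(E_0-E)^{-1/2}\big),
\]
and the same bounds hold for $H_1$. As $|\beta'|\leq C_0/(E-s)$, there is a constant $A$ such that $|\Phi'|\geq ct$ for $E-s\geq A/t$. The interval $E-s\leq A/t$ contributes at most $Cs^{d-1/2}t^{-1/2}$. On the remaining interval, if it is not empty,
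\[
H(E,\Phi)=\frac d{dE}\,\frac{H_1(E,\Phi)}{\Phi'}-\frac{(\partial_EH_1)(E,\Phi)}{\Phi'}+\frac{H_1(E,\Phi)\,\Phi''}{\Phi'^2},\qquad|\Phi''|\leq C\big(t+(E-s)^{-2}\big).
\]
By the bounds above, the integral of each of the three terms is at most $Cs^{d-1/2}t^{-1/2}$.
\end{proof}

\end{document}
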